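\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\sc Proof.} }
\newcommand{\epr}{\hfill$\blacksquare$\medskip\par}

\begin{document}
\title{\bf Strong converse and sharp adaptation\\ for convex classes of densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the exact asymptotics of the minimax error over an arbitrary convex class of densities, in $L_2$ and in other Hilbert norms. We construct an aggregate that combines the values of a given estimator on many perturbed subsamples. With high probability it attains, up to a small remainder, any accuracy that the estimator attains with exponentially small probability. We deduce a strong converse for every infinite-dimensional convex class of uniformly bounded densities that contains the uniform density: all minimax quantiles of the squared $L_2$ error are asymptotically equal to the minimax risk $R_n$, so that one constant is exact for all loss functions. The quantiles of levels $e^{-t}$ and $1-e^{-t}$ differ by at most a multiple of $R_n^{2/3}(t/n)^{1/3}+t/n$, and a lower bound shows that the cube root is optimal. Finally, we prove that a single estimator is sharp asymptotically minimax, for all these losses at once, over any countable collection of nested scales of convex classes with nonparametric rates.
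\end{abstract}

\medskip
{\footnotesize {\it Short title:} Strong converse for convex classes.}

\section{Introduction}

Let $X_1,\dots,X_n$ be independent observations with an unknown density $p$ with respect to a probability measure $\mu$ on a space $\cX$, for instance the Lebesgue measure on $[0,1]^d$. We wish to estimate $\theta(p)$, where $\theta$ is an affine map with values in a separable Hilbert space $\HH$ with norm $\|\cdot\|$. The main example, called {\it the $L_2$ case}, is $\theta(p)=p$ and $\HH=L_2(\mu)$. Other examples are a derivative of $p$ and the mixing density in a deconvolution problem. The difficulty of estimation over a class $\cP$ can be measured by the minimax risk
$$
R_n(\cP)=\inf_T\sup_{p\in\cP}E_p^n\|T-\theta(p)\|^2,
$$
or by the minimax quantile of level $\alpha\in(0,1)$,
$$
Q_n(\cP,\alpha)=\inf\Big\{r\ge0:\ \inf_{p\in\cP}P_p^n\big(\|T-\theta(p)\|^2\le r\big)\ge\alpha\ \text{ for some }T\Big\}.
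$$
Here $T$ runs over all estimators, possibly randomized. When one looks for exact constants rather than rates, two problems arise.

\begin{enumerate}
\item {\bf Problem (S): strong converse.} Decide whether
\begin{equation}\label{S}
Q_n(\cP,\alpha)=(1+o(1))R_n(\cP),\qquad\forall\,\alpha\in(0,1),
\end{equation}
and find how far apart the quantiles can be for finite $n$. Property \eqref{S} says that the minimax risk is a threshold. A slightly larger error can be guaranteed with probability close to one, and a slightly smaller error cannot be guaranteed with any fixed positive probability. If it fails, the exact constant depends on the loss function.

\item {\bf Problem (A): sharp adaptation.} Given a family of classes, find one estimator whose squared error is at most $(1+o(1))R_n(\cP)$ on every class $\cP$ of the family, in expectation and with high probability.
\end{enumerate}

The theory of exact constants began with the theorem of Pinsker (1980) on ellipsoids in Gaussian white noise. Tsybakov (1997) extended it to general functions of the $L_2$ error, which settles Problem (S) for Sobolev ellipsoids in that model. Sharp adaptation on ellipsoids is due to Efromovich and Pinsker (1984). It was carried over to densities by Efromovich (1985) and Golubev (1992), and to inverse problems by Cavalier and Tsybakov (2002). Zhang (2005) treated Besov bodies in the Gaussian model. Our starting point is the paper of Rigollet and Tsybakov (2007), who obtain sharp adaptation on multivariate Sobolev classes by aggregating kernel density estimators. All these results use a description of an asymptotically minimax procedure. Nemirovski (2000) observed in the Gaussian model that, for the mean squared risk, aggregation can give sharp adaptation without such a description. We build on this idea for Problem (A).

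For general classes of densities, the available theory gives the order of $R_n$ [Birg\'e (1983), Yang and Barron (1999), Shrotriya and Neykov (2022)]. Ma, Verchand and Samworth (2024) determine minimax quantiles up to constant factors in a range of models. Venkataramanan and Johnson (2018) show for particular classes that the probability of error tends to one below a sufficiently small multiple of the minimax rate. We know of no earlier result on \eqref{S} for general convex classes.

We solve both problems using convexity of the class in place of any information on its shape. Let $\cP_0(L)$ be the set of all densities bounded by $L\ge1$. In the $L_2$ case, let $\cP\subset\cP_0(L)$ be convex and contain the uniform density $1$. We prove that, for all $n\ge2$ and $t\ge1$,
\begin{equation}\label{window}
Q_n(\cP,1-e^{-t})-Q_n(\cP,e^{-t})\le C(L)\Big\{R_n(\cP)^{2/3}\Big(\frac tn\Big)^{1/3}+\frac tn\Big\}.
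\end{equation}
Moreover, for $\cP\ne\{1\}$, property \eqref{S} holds if and only if $\cP$ is infinite-dimensional. The fluctuations of a linear estimator suggest the smaller width $(R_nt/n)^{1/2}$ in \eqref{window}. We show that the cube root is the correct order for convex classes. For a general $\theta$, the condition for \eqref{S} is that the two-point lower bound be negligible compared with $R_n$. Under a similar condition we solve Problem (A) for every countable union of nested scales, with no regularity assumption on the way the classes depend on their index.

The method is a form of sample splitting. Rigollet and Tsybakov (2007) average their aggregates over splits with equal weights. We treat the values of one estimator on many perturbed subsamples as a dictionary, and let a validation sample choose the weights. A reverse hypercontractive inequality shows that the dictionary contains a good element with high probability, even if the estimator is good only very rarely. The use of such inequalities for strong converses in information theory is due to Liu, van Handel and Verd\'u (2018).

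Our results do not evaluate $R_n$, and the procedures are not meant to be computationally efficient. Since $\mu$ is arbitrary, the general statements apply to classes on $\mathbb R^d$ that have an integrable envelope. They do not apply to the full Sobolev classes on $\mathbb R^d$, which have none.

Section~\ref{s2} gives an oracle inequality for aggregation of fixed elements of $\HH$. Section~\ref{s3} introduces aggregation over splits. Problem (S) is treated in Section~\ref{s4}, the matching lower bounds in Section~\ref{s5}, and Problem (A) in Section~\ref{s6}. The symbols $c,c_i$ denote positive absolute constants. All classes are nonempty, and $\theta$ is affine on the convex hull of their union and bounded on each of them.

\section{Oracle inequality for aggregation in convex models}\label{s2}

Let $h^2(p,q)=\frac12\int(\sqrt p-\sqrt q)^2d\mu$. The {\it modulus} of a convex class $\cP$ is
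$$
\omega_\cP(z)\triangleq\sup\big\{\|\theta(p)-\theta(q)\|^2:\ p,q\in\cP,\ h^2(p,q)\le z\big\},\qquad z>0 .
$$
Replacing $q$ by $p+(q-p)/a$ and using the convexity of $h^2(p,\cdot)$, we get
\begin{equation}\label{scal}
\omega_\cP(az)\le a^2\omega_\cP(z),\qquad\forall\,a\ge1 .
\end{equation}
In the $L_2$ case, $(p-q)^2\le4L(\sqrt p-\sqrt q)^2$ gives
\begin{equation}\label{modL2}
\omega_\cP(z)\le8Lz\qquad\text{if }\cP\subset\cP_0(L).
\end{equation}
We use the following theorem of Le Cam and Birg\'e [Birg\'e (1984), Le Cam (1986), Chapter 16]. If $\mathcal A$ and $\mathcal B$ are convex sets of densities and $h^2(p,q)\ge z$ for all $p\in\mathcal A$, $q\in\mathcal B$, then some test of $\mathcal A$ against $\mathcal B$ based on $\ell$ observations has both maximal error probabilities at most $e^{-\ell z}$. The next lemma is essentially due to Donoho and Liu (1991).

\begin{lemma}\label{lin}
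Let $\cP$ be convex, $u\in\HH$, $\|u\|=1$ and $x\ge1$. There is an estimator $y$ based on $\ell$ observations such that, for all $p\in\cP$,
$$
P_p^\ell\big(|y-\langle u,\theta(p)\rangle|^2>\omega_\cP(4x/\ell)\big)\le e^{-x}.
$$
\end{lemma}
\pf Write $F(p)=\langle u,\theta(p)\rangle$ and $d_k=2^k\omega_\cP(4x/\ell)^{1/2}$. If $d_0=0$, then $\theta$ is constant on $\cP$ by \eqref{scal}, so assume $d_0>0$. Call $[jd_k,(j+1)d_k]$, $j\in\mathbb Z$, a cell of level $k$. By \eqref{scal}, the convex sets $\{p\in\cP:F(p)<jd_k\}$ (``left'') and $\{p\in\cP:F(p)>(j+1)d_k\}$ (``right'') are separated by $2^{k+2}x/\ell$ in $h^2$. Attach to the cell a test between them with errors at most $\exp(-2^{k+2}x)$. If one of the sets is empty, a constant test will do.

Start with $y_{k_0}=0$, where $\sup_\cP|F|\le d_{k_0}$. Given $y_{k+1}\in d_{k+1}\mathbb Z$, the interval $[y_{k+1}-d_{k+1},y_{k+1}+d_{k+1}]$ consists of four cells of level $k$. Let $y_k$ be the left endpoint of the first of them whose test answers ``left'', or the right endpoint of the interval if there is no such cell. If $F(p)$ lies in the interval and the four tests make no error, then $|y_k-F(p)|\le d_k$. Hence $|y_0-F(p)|\le d_0$ unless, for some $k$, an error occurs in one of the at most eight cells of level $k$ contained in $[F(p)-4d_k,F(p)+4d_k]$. This has probability at most $8\sum_{k\ge0}\exp(-2^{k+2}x)\le e^{-x}$. \epr

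Now let $f_1,\dots,f_N$ be fixed elements of $\HH$. We combine the $Q$-aggregation criterion [Rigollet (2012), Dai, Rigollet and Zhang (2012)] with Lemma~\ref{lin}. Related results are in Bellec (2017) for the $L_2$ case and in Juditsky and Nemirovski (2021) for aggregation by convex tests. In view of Section~\ref{s6}, we allow several nested models.

\begin{theorem}\label{agg}
Let $\cQ_1\subset\dots\subset\cQ_K$ be convex classes and $t\ge1$. There is an aggregate $\tilde f$ based on $\ell$ observations such that, for all $k$ and all $p\in\cQ_k$, with probability at least $1-e^{-t}$,
$$
\|\tilde f-\theta(p)\|^2\le\min_{j\le N}\|f_j-\theta(p)\|^2+c_1\,\omega_{\cQ_k}\Big(\frac{t+\log(NK)}{\ell}\Big).
$$
\end{theorem}
\pf We may assume that the $f_j$ are distinct and $N\ge2$. Put $x=t+\log(N^2K)$, $\delta_k=\omega_{\cQ_k}(4x/\ell)^{1/2}$ and $u_{ij}=(f_i-f_j)/\|f_i-f_j\|$. For each pair $i\ne j$ and each $l\le K$, Lemma~\ref{lin} applied to $\cQ_l$ gives a confidence interval $I_l$ of half-length $\delta_l$ for $\langle u_{ij},\theta(p)\rangle$. Let $y_{ij}$ be the midpoint of $\bigcap_{l\ge l_0}I_l$, where $l_0$ is the least index for which this set is nonempty. Let $\hat\theta$ minimize $\max_{i\ne j}|\langle u_{ij},v\rangle-y_{ij}|$ over $v\in\HH$, which is a finite-dimensional problem.

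Fix $p\in\cQ_k$ and write $\theta=\theta(p)$. With probability at least $1-e^{-t}$, all the intervals with $l\ge k$ cover their targets. Then $|y_{ij}-\langle u_{ij},\theta\rangle|\le2\delta_k$, and therefore
\begin{equation}\label{inner}
|\langle f_i-f_j,\hat\theta-\theta\rangle|\le4\delta_k\|f_i-f_j\|,\qquad\forall\,i,j .
\end{equation}
For a probability vector $\lambda$ write $f_\lambda=\sum_i\lambda_if_i$. Let $\hat\lambda$ minimize
$$
G(\lambda)=\|f_\lambda-\hat\theta\|^2+\sum_i\lambda_i\|f_i-\hat\theta\|^2,
$$
and set $\tilde f=f_{\hat\lambda}$. Since $G$ is quadratic, its value at the $j$th vertex of the simplex is at least $G(\hat\lambda)+\|\tilde f-f_j\|^2$. With $S^2=\sum_i\hat\lambda_i\|f_i-f_j\|^2$, this reads $\|\tilde f-\hat\theta\|^2\le\|f_j-\hat\theta\|^2-S^2/2$. By \eqref{inner},
$$
\|\tilde f-\theta\|^2-\|f_j-\theta\|^2\le-\frac{S^2}2+2\langle\tilde f-f_j,\hat\theta-\theta\rangle\le-\frac{S^2}2+8\delta_kS\le32\delta_k^2 .
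$$
The theorem follows from \eqref{scal}. \epr

\section{Sample splitting and aggregation over splits}\label{s3}

Let $\nu$ be a known probability measure and $0<\eps\le1/2$. To {\it refresh} a sample means to replace each of its coordinates, independently and with probability $\eps$, by a new draw from $\nu$. For $\sigma=\nu$ the next lemma is a case of the reverse hypercontractive inequality of Mossel, Oleszkiewicz and Sen (2013). We need $\sigma\ne\nu$ because the statistician cannot draw from the unknown law.

\begin{lemma}\label{rh}
Let $\sigma\le b\nu$ be a probability measure, let $W$ have law $\sigma^n$, and let $Z$ be obtained by refreshing $W$. Put $s=\eps/(8\log(eb))$. For every measurable $\varphi$ with values in $[0,1]$ and $E\varphi(Z)>0$,
$$
E\Big[\big(E[\varphi(Z)\mid W]\big)^{-s}\Big]\le\frac1{E\varphi(Z)}\,.
$$
\end{lemma}
\pf For $y>0$ put $z=(1-\eps)y+\eps$ and
$$
F(y)=z^{-s}-1+(1-\eps)(y^s-1),\qquad\psi(y)=1+s(y-1)-y^s\ge0 .
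$$
We first show that
\begin{equation}\label{point}
F(y)\le(\eps/b)\,\psi(y),\qquad\forall\,y>0 .
\end{equation}
We have $F(1)=\psi(1)=0$ and $F'(y)=s(1-\eps)(y^{s-1}-z^{-s-1})$. If $y\le1$, then $z\ge y^{1-\eps}$ and $(1-\eps)(1+s)\le1-s$ give $F'(y)\ge0$. Thus $F\le0$ on $(0,1]$.

If $y=e^v>1$, then $\log(y/z)\ge\eps(1-e^{-v})\ge\eps v/(1+v)$, so
$$
F'(y)=s(1-\eps)y^{s-1}\big\{1-y^{-2s}(y/z)^{1+s}\big\}\le sy^{s-1}\Big(2sv-\frac{\eps v}{1+v}\Big)_+ .
$$
For $1+v\le4\log(eb)$ the right side is zero, while $\psi'(y)\ge0$. For larger $v$ we have $e^{v/4}\ge b$, and
$$
\psi'(y)=sy^{s-1}(y^{1-s}-1)\ge sy^{s-1}(e^{v/2}-1)\ge sy^{s-1}\frac v2\,e^{v/4}\ge sy^{s-1}\frac{bv}2 .
$$
Since $2s\le\eps/2$, we get $F'\le(\eps/b)\psi'$ on $(1,\infty)$. This proves \eqref{point}.

Let $\tau=(1-\eps)\sigma+\eps\nu$ and $Af=(1-\eps)f+\eps\int f\,d\nu$. Let $f$ be bounded, bounded away from zero, and such that $\int f\,d\nu=1$. By \eqref{point} and $\sigma\le b\nu$,
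$$
\int(Af)^{-s}d\sigma+\int f^sd\tau-2=\int F(f)\,d\sigma-\eps\int\psi(f)\,d\nu\le0 .
$$
So the product of the two integrals on the left is at most $1$. With the notation $\|g\|_{a,\sigma}=(\int g^ad\sigma)^{1/a}$, homogeneity gives
\begin{equation}\label{one}
\|Af\|_{-s,\sigma}\ge\|f\|_{s,\tau}
\end{equation}
without the normalization of $f$.

Next we show $\|A^{\otimes n}f\|_{-s,\sigma^n}\ge\|f\|_{s,\tau^n}$ by induction on $n$. Let $g$ be the result of applying $A$ to the last $n-1$ variables of $f$. Then
$$
\|A^{\otimes n}f\|_{-s,\sigma^n}\ge\big\|\,\|g\|_{s,\tau}\big\|_{-s,\sigma^{n-1}}\ge\big\|\,\|g\|_{-s,\sigma^{n-1}}\big\|_{s,\tau}\ge\|f\|_{s,\tau^n}.
$$
The first step is \eqref{one} in the first variable. The second is the concavity of the harmonic mean, applied to $g^s$. The third is the induction hypothesis. Finally, take $f=\varphi+\delta$, let $\delta\downarrow0$, and use $\varphi^s\ge\varphi$. \epr

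Let $T_1,\dots,T_M$ be estimators defined on samples of size $n$. To avoid questions of measurability, we assume that estimators to be aggregated take countably many values. Any estimator can be brought to this form by an arbitrarily small change in norm. Fix $b\ge1$ and $t\ge1$, take $s$ as in Lemma~\ref{rh}, and put $N=\lceil3te^{4t/s}\rceil$. The {\it aggregate over splits} is defined as follows.
\begin{enumerate}
\item Put each index $i$, independently and with probability $\eps$, in a validation set $V$. Form $W$ from $X_1,\dots,X_n$ by replacing each $X_i$, $i\in V$, by a draw from $\nu$.
\item Refresh $W$ independently $N$ times, obtaining samples $Z^1,\dots,Z^N$.
\item Aggregate the $MN$ elements $T_j(Z^l)$ as in Theorem~\ref{agg}, with $3t$ in place of $t$, using the observations $X_i$, $i\in V$.
\end{enumerate}
Write $P$ for the measure with density $p$, and set
$$
\kappa=(1-\eps)^2,\qquad P_\eps=\kappa P+(1-\kappa)\nu .
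$$

\begin{theorem}\label{split}
Let $\cQ_1\subset\dots\subset\cQ_K$ be convex classes. There is an estimator $\tilde\theta$ with the following property. If $p\in\cQ_k$, $P\le b\nu$, and $r\ge0$ satisfies
\begin{equation}\label{luck}
\max_{j\le M}P_\eps^n\big(\|T_j-\theta(p)\|^2\le r\big)\ge e^{-t},
\end{equation}
then, with $P_p^n$-probability at least $1-e^{-t}$,
\begin{equation}\label{main}
\|\tilde\theta-\theta(p)\|^2\le r+c_2\,\omega_{\cQ_k}\Big(\frac{t\log(eb)}{\eps^2n}+\frac{\log(MK)}{\eps n}\Big).
\end{equation}
\end{theorem}
\pf If $\eps n<24t$, the argument of the modulus exceeds $1/12$. The constant estimator $\theta(q)$, $q\in\cQ_1$, has squared error at most $\omega_{\cQ_k}(1)$, and \eqref{main} follows from \eqref{scal}.

Otherwise let $\tilde\theta$ be the aggregate over splits. The sample $W$ has law $\sigma^n$ with $\sigma=(1-\eps)P+\eps\nu\le b\nu$, and each $Z^l$ has law $P_\eps^n$. Let $j$ attain the maximum in \eqref{luck}. Let $\varphi(z)$ be the probability, over the randomization of $T_j$, that $\|T_j(z)-\theta(p)\|^2\le r$. Put $g(W)=E[\varphi(Z^1)\mid W]$. By Lemma~\ref{rh} and Markov's inequality, $g(W)\le e^{-4t/s}$ has probability at most $e^{-4t}e^t=e^{-3t}$. Outside this event, the conditional probability that all the $T_j(Z^l)$ have squared error larger than $r$ is at most $\exp(-Ng(W))\le e^{-3t}$.

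By Chernoff's bound, $|V|<\eps n/2$ has probability at most $e^{-\eps n/8}\le e^{-3t}$. Given $V$ and the elements $T_j(Z^l)$, the validation observations are independent with density $p$. So Theorem~\ref{agg} applies conditionally, and its conclusion fails with probability at most $e^{-3t}$. Since $4e^{-3t}\le e^{-t}$ and $\log N\le ct\log(eb)/\eps$, we obtain \eqref{main} from \eqref{scal}. \epr

The proof allows $\nu$ to live on a space larger than $\cX$. A useful choice is
\begin{equation}\label{blank}
\nu=(1-1/n)\,\delta_\partial+\mu/n,
\end{equation}
where the extra point $\partial$ stands for a deleted observation. Refreshing then amounts to subsampling, with the occasional insertion of a point drawn from $\mu$. For $p\in\cP_0(L)$ and $n\ge2$ we may take $b=nL$, and
\begin{equation}\label{dom}
P_\eps^n\ge(1-1/n)^n\big(\kappa P+(1-\kappa)\delta_\partial\big)^n\ge\tfrac14\big(\kappa P+(1-\kappa)\delta_\partial\big)^n .
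\end{equation}
This gives an oracle inequality at each individual density. Its benchmark is an extreme lower quantile of the error of an arbitrary estimator.

\begin{cor}\label{indiv}
In the $L_2$ case, let $n\ge2$, $t\ge1$, and let $T$ be an estimator based on $m\le(1-2\eps)n$ observations. There is an estimator $\tilde p$ such that, whenever $p\in\cP_0(L)$ and $P_p^m(\|T-p\|^2\le r)\ge e^{-t}$,
$$
P_p^n\Big(\|\tilde p-p\|^2\le r+c_3\frac{Lt\log(enL)}{\eps^2n}\Big)\ge1-e^{-t}.
$$
\end{cor}
\pf Let $T_1$ apply $T$ to the first $m$ coordinates different from $\partial$, and return $0$ if there are fewer. A binomial variable with parameters $(n,\kappa)$ is at least $\lfloor\kappa n\rfloor\ge m$ with probability at least $1/2$. By \eqref{dom}, the left side of \eqref{luck} is at least $e^{-t}/8\ge e^{-4t}$. Apply Theorem~\ref{split} with $4t$ and $\cQ_1=\cP_0(L)$, and use \eqref{modL2}. \epr

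\section{Minimax quantiles of convex classes}\label{s4}

On a convex class, the observations lost by splitting can be replaced by simulated ones at the price of a factor close to one. We state this for several classes at once.

\begin{lemma}\label{classes}
Let $n\ge2$, $t\ge1$, $0<\eps\le1/2$ and $L\ge1$. Let $\cP_1,\dots,\cP_M$ and $\cQ_1\subset\dots\subset\cQ_K$ be convex classes, and let $r_j>Q_n(\cP_j,e^{-t})$. Put $B=\log(eL)$ if every $\cP_j$ contains the uniform density, and $B=\log(enL)$ otherwise. There is an estimator $\tilde\theta$ such that, for all $j,k$ and all $p\in\cP_j\cap\cQ_k\cap\cP_0(L)$, with probability at least $1-e^{-t}$,
$$
\|\tilde\theta-\theta(p)\|^2\le(1+30\eps)\,r_j+c_4\,\omega_{\cQ_k}\Big(\frac{Bt}{\eps^2n}+\frac{\log(MK)}{\eps n}\Big).
$$
\end{lemma}
\pf Choose a countably valued estimator $U_j$ whose squared error is at most $r_j$ with probability at least $e^{-t}$, at every density of $\cP_j$. Fix $q_j\in\cP_j$, and set
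$$
T_j=\theta(q_j)+\kappa^{-1}\big(U_j-\theta(q_j)\big).
$$
For $p\in\cP_j$, the density $p'=\kappa p+(1-\kappa)q_j$ belongs to $\cP_j$, and $T_j-\theta(p)=\kappa^{-1}(U_j-\theta(p'))$. Since $\kappa^{-2}\le1+30\eps$,
$$
P_{p'}^n\big(\|T_j-\theta(p)\|^2\le(1+30\eps)r_j\big)\ge e^{-t}.
$$
If every $\cP_j$ contains $1$, take $q_j=1$, $\nu=\mu$ and $b=L$. The last display is then \eqref{luck}, and Theorem~\ref{split} applies. Otherwise take $\nu$ as in \eqref{blank}, and let $T_j$ begin by replacing every $\partial$ with an independent draw from $q_j$. By \eqref{dom}, condition \eqref{luck} holds with $3t$ in place of $t$. We conclude by Theorem~\ref{split} and \eqref{scal}. \epr

In the rest of this section $\cP\subset\cP_0(L)$ is a convex class, which we drop from the notation. As above, $B=\log(eL)$ if $1\in\cP$, and $B=\log(enL)$ otherwise. Markov's inequality gives
\begin{equation}\label{markov}
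(1-\alpha)\,Q_n(\alpha)\le R_n .
\end{equation}

\begin{theorem}\label{quant}
For all $n\ge2$, $t\ge1$ and $0<\eps\le1/2$,
\begin{equation}\label{q1}
Q_n(1-e^{-t})\le(1+30\eps)\,Q_n(e^{-t})+c_4\,\omega\Big(\frac{Bt}{\eps^2n}\Big).
\end{equation}
In particular, in the $L_2$ case,
\begin{equation}\label{q2}
Q_n(1-e^{-t})-Q_n(e^{-t})\le c_5\Big\{Q_n(e^{-t})^{2/3}\Big(\frac{LBt}n\Big)^{1/3}+\frac{LBt}n\Big\}.
\end{equation}
\end{theorem}
\pf Apply Lemma~\ref{classes} with $M=K=1$ and $\cP_1=\cQ_1=\cP$, and let $r_1$ decrease to $Q_n(e^{-t})$. For \eqref{q2}, use \eqref{modL2} and take $\eps^3=\min\{1/8,\,LBt/(nQ_n(e^{-t}))\}$. \epr

Inequality \eqref{window} follows from \eqref{markov} and \eqref{q2}. We now turn to general losses. Let $\cW$ be the set of nondecreasing functions $w:[0,\infty)\to[0,\infty)$ that are continuous at $1$ and bounded by a polynomial. In the next statement the class may depend on $n$.

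\begin{cor}\label{losses}
Assume that $R_n>0$ and
\begin{equation}\label{cond}
\omega(B/n)=o(R_n),\qquad n\to\infty .
\end{equation}
Then \eqref{S} holds and, for every $w\in\cW$,
$$
\lim_{n\to\infty}\ \inf_T\sup_{p\in\cP}E_p^n\,w\Big(\frac{\|T-\theta(p)\|^2}{R_n}\Big)=w(1).
$$
\end{cor}
\pf By \eqref{scal}, we can let $\eps\to0$ and $t\to\infty$ so slowly that $\omega(Bt/(\eps^2n))=o(R_n)$. Put $r=Q_n(e^{-t})$ and
$$
\rho=(1+30\eps)(r+\eps R_n)+c_4\,\omega\big(Bt/(\eps^2n)\big).
$$
By \eqref{markov}, $r\le(1+o(1))R_n$ and $\rho=r+o(R_n)$.

For each $k\ge0$, Lemma~\ref{classes} with $2^kt$ in place of $t$, together with \eqref{scal}, gives an estimator $\tilde\theta_k$ such that $\|\tilde\theta_k-\theta(p)\|\le2^k\sqrt\rho$ with probability at least $1-\exp(-2^kt)$. Let $\mathcal E_k$ be the event that these bounds hold for all indices $j\ge k$. Its complement has probability at most $2\exp(-2^kt)$. Following Lepski (1990), set $\theta^*=\tilde\theta_{\hat k}$, where
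$$
\hat k=\min\big\{k:\ \|\tilde\theta_k-\tilde\theta_j\|\le2^{j+1}\sqrt\rho,\ \forall\,j>k\big\}.
$$
On $\mathcal E_k$ we have $\hat k\le k$. Hence $Y=\|\theta^*-\theta(p)\|^2/\rho$ satisfies $Y\le9\cdot4^k$ on $\mathcal E_k$, and $Y\le1$ on $\mathcal E_0$. For every $a\ge0$, uniformly in $p\in\cP$,
\begin{equation}\label{ui}
E_p^n\big[Y^a\mathbf 1_{\{Y>1\}}\big]\le2\sum_{k\ge0}(9\cdot4^{k+1})^a\exp(-2^kt)\to0 .
\end{equation}
Taking $a=1$ gives $R_n\le(1+o(1))\rho$. So both $r/R_n$ and $\rho/R_n$ tend to $1$. For fixed $\alpha$ and large $n$ we have $r\le Q_n(\alpha)\le\rho$, which proves \eqref{S}.

By \eqref{ui}, the maximal $w$-risk of $\theta^*$ is at most $w(\rho/R_n)+o(1)$. By the definition of $r$, the maximal $w$-risk of any estimator is at least $(1-e^{-t})\,w((1-\eps)r/R_n)$. Both bounds tend to $w(1)$. \epr

In the $L_2$ case, condition \eqref{cond} holds as soon as $nR_n/\log n\to\infty$. For a fixed class containing the uniform density we get a complete answer to Problem (S).

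\begin{cor}\label{dich}
In the $L_2$ case, let $\cP\subset\cP_0(L)$ be convex, with $1\in\cP$ and $\cP\ne\{1\}$. Then \eqref{S} holds if and only if the linear span of $\cP$ is infinite-dimensional. In that case the conclusion of Corollary~\ref{losses} holds, and for every $\eta\in(0,1)$ and all large $n$, both
$$
\inf_T\sup_{p\in\cP}P_p^n\big(\|T-p\|^2>(1+\eta)R_n\big)\quad\text{and}\quad\sup_T\inf_{p\in\cP}P_p^n\big(\|T-p\|^2\le(1-\eta)R_n\big)
$$
are at most $\exp\{-c_6\eta^3nR_n/(L\log(eL))\}$.
\end{cor}
\pf The subclass $\cP'=(1+\cP)/2$ consists of densities bounded below by $1/2$. On $\cP'$ the Kullback--Leibler divergence is at most twice the squared $L_2$ distance.

Suppose that the span is infinite-dimensional. For every $k$ and all large $n$, the class $\cP'$ contains a $k$-dimensional Euclidean cube with edge $n^{-1/2}$. Assouad's lemma [Tsybakov (2009), Chapter 2] gives $nR_n\ge ck$. So $nR_n\to\infty$, and \eqref{cond} follows from \eqref{modL2}. Now put $t=c_6\eta^3nR_n/(LB)$. If $c_6$ is small, the right side of \eqref{q2} is at most $\eta R_n/2$. The interval $[Q_n(e^{-t}),Q_n(1-e^{-t})]$ contains $Q_n(1/2)=(1+o(1))R_n$. For large $n$ it therefore lies strictly between $(1-\eta)R_n$ and $(1+\eta)R_n$, which gives both bounds.

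Suppose that the span has finite dimension $k$. The projection estimator gives $0<R_n\le Lk/n$ [Rigollet and Tsybakov (2007), Theorem 2.1]. For large $n$, the class $\cP'$ contains two densities at squared distance $9R_n$. The divergence between the corresponding laws of the sample is at most $18Lk$, so the error of every test between them is bounded away from zero. Hence $Q_n(\alpha)\ge2R_n$ for some fixed $\alpha<1$. \epr

An estimator that receives $m$ bits of advice, depending in any way on $p$ and on the data, can be imitated with probability $2^{-m}$ by guessing the advice. Corollary~\ref{dich} thus shows that $o(nR_n)$ bits of advice cannot improve the exact constant.

\section{Lower bounds and optimality of the cube root}\label{s5}

We first show that \eqref{q2} cannot be improved.

\begin{theorem}\label{lower}
Let $t\ge20$ and $t/n\le r\le1/16$. In the $L_2$ case on $[0,1]^2$ there is a convex class $\cP$ with $1\in\cP\subset\cP_0(3/2)$ such that $r\le Q_n(\cP,e^{-t})\le2r$ and, for every $\alpha>1/2$,
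$$
Q_n(\cP,\alpha)-Q_n(\cP,e^{-t})\ge\frac1{10}\,r^{2/3}\Big(\frac tn\Big)^{1/3}.
$$
\end{theorem}
\pf Put $\delta=\frac15(t/(nr))^{1/3}\le1/5$ and $\gamma=\sqrt{\delta r}$. Let $(\xi_j)$ and $(\zeta_{ij})$ be two enumerations of the Rademacher functions on $[0,1]$, and let $q_j(x,y)=1+\gamma\xi_j(y)$.

Consider the problem of identifying $j\in\{1,\dots,J\}$ from a sample of size $n$ with density $q_j$. The best average probability of success is
$$
\pi_J=\frac1J\int\max_{j\le J}q_j^{\otimes n}\le\frac{(5/4)^n}J .
$$
By symmetry, the maximum likelihood rule $\hat\jmath$ with random tie-breaking succeeds with probability $\pi_J$ under each $q_j$. This rule uses only the $y$-coordinates. Let $J$ be the least integer with $\pi_J\le1/8$. Since $\pi_1=1$ and $J\pi_J$ is nondecreasing, we have $\pi_J\ge1/16$. Let $\cP$ be the convex hull of $1$ and of the densities
$$
p_{ij}(x,y)=q_j(x,y)+\sqrt r\,\zeta_{ij}(x),\qquad i\ge1,\quad1\le j\le J .
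$$
The theorem follows from the inequalities
\begin{align}
&Q_n(\cP,e^{-t})\le r+\gamma^2/4,\label{lo1}\\
&Q_n(\cP,e^{-t})\ge r,\qquad Q_n(\cP,\alpha)\ge r+3\gamma^2/4\quad(\alpha>1/2).\label{lo2}
\end{align}

\noindent{\bf Proof of \eqref{lo1}.} Let $T$ be equal to $1$ or to $q_{\hat\jmath}$, with probability $1/2$ each. Write $p=1+\sum\lambda_{ij}(p_{ij}-1)$, where $\lambda_{ij}\ge0$ and $\sum\lambda_{ij}\le1$. If all $\lambda_{ij}\le1-\delta$, then $\|p-1\|^2\le(1-\delta)r+\gamma^2=r$, and $T$ succeeds with probability at least $1/2$.

Otherwise some $\lambda_{ij}$ exceeds $1-\delta$. The $y$-marginal $\bar p$ of $p$ then satisfies $\|\bar p-q_j\|^2\le2\delta^2\gamma^2$, and so $\|p-q_j\|^2\le r+\gamma^2/4$. As $\bar p\ge3/4$, the Kullback--Leibler divergence $D$ of $P_{q_j}^n$ from $P_{\bar p}^n$ is at most $3n\delta^2\gamma^2=3t/125$. The data processing inequality gives
$$
D\ge\pi_J\log\frac1{P_p^n(\hat\jmath=j)}-\log2 .
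$$
Thus $P_p^n(T=q_j)\ge2^{-17}e^{-48t/125}\ge e^{-t}$, because $t\ge20$.

\medskip\noindent{\bf Proof of \eqref{lo2}.} Fix an estimator $T$ and an index $j$, and let $i\to\infty$. Since $\zeta_{ij}\to0$ weakly, $\|T-p_{ij}\|^2\to r+\|T-q_j\|^2$ for every value of $T$. The functions $p_{ij}^{\otimes n}-q_j^{\otimes n}$, $i\ge1$, are uniformly bounded. Given the $y$-coordinates they are independent and centered under the Lebesgue measure, so they are orthogonal and tend to zero weakly. It follows that, for every $r'$,
$$
\limsup_{i\to\infty}P_{p_{ij}}^n\big(\|T-p_{ij}\|^2\le r'\big)\le P_{q_j}^n\big(\|T-q_j\|^2\le r'-r\big).
$$
For $r'<r$ the right side is zero, which gives the first inequality. Now let $r'=r+3\gamma^2/4$. The mean squared distance from any function to $k$ of the $q_j$ is at least $\gamma^2(1-1/k)$. So at most four indices satisfy $\|T-q_j\|^2\le3\gamma^2/4$. Choosing one of them at random is a rule for identifying $j$. Hence the average over $j$ of the right side is at most $4\pi_J\le1/2$, which gives the second inequality. \epr

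Theorems~\ref{quant} and~\ref{lower} together determine the largest possible width.

\begin{cor}
Let $t\ge20$ and $t/n\le r\le1/16$. In the $L_2$ case, consider all convex classes on $[0,1]^2$ with $1\in\cP\subset\cP_0(3/2)$ and $Q_n(\cP,e^{-t})\le2r$. The supremum of $Q_n(\cP,1-e^{-t})-Q_n(\cP,e^{-t})$ over these classes equals $r^{2/3}(t/n)^{1/3}$, up to absolute constant factors.
\end{cor}

Convexity cannot be dropped from Theorem~\ref{quant}. Take $\gamma=1/4$ and define $J$ as in the last proof. For the class $\{q_1,\dots,q_J\}$, that proof gives $Q_n(1/16)=0$ and $Q_n(\alpha)\ge3/64$ for $\alpha>1/2$, however large $n$ is. The Hilbert norm cannot be replaced by any other $L_q$ norm either.

\begin{prop}\label{Lq}
Let $1\le q<\infty$, $q\ne2$. There are convex classes $\cP_+,\cP_-\subset\cP_0(3/2)$ on $[0,1]$ and numbers $a_0<a_1$ with the following properties. Each class lies in an $L_q$ ball of radius $a_0$, and for all $n$, all $a<a_1$ and all estimators $T$,
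$$
\inf_{p\in\cP_+\cup\cP_-}P_p^n\big(\|T-p\|_q\le a\big)\le1/2 .
$$
\end{prop}
\pf Let $g_i(x)=1/2$ if the $i$th ternary digit of $x$ is $0$, and $g_i(x)=-1/4$ otherwise. These functions are independent, identically distributed and centered. Let $\cP_\pm$ be the convex hull of $\{1\pm g_i:i\ge1\}$. Put $a_1=\|g_1\|_q$ and $a_0=\min_{u\in\mathbb R}\|g_1-u\|_q$. Each class lies within $a_0$ of a constant function. The derivative of $\|g_1-u\|_q^q$ at $u=0$ is a nonzero multiple of $2^{q-1}-2$, so $a_0<a_1$.

For $f\in L_q$, approximation by functions of finitely many digits shows that $\|f\mp g_i\|_q^q$ tends to $\iint|f(x)\mp g_1(y)|^qdx\,dy$. By convexity, the average of these two limits is at least $a_1^q$. So there is a sign $S$, depending on $T$, with $\lim_i\|T-1-Sg_i\|_q\ge a_1$. Choose $s$ such that $S=s$ has probability at least $1/2$ under the uniform density. The densities $(1+sg_i)^{\otimes n}$ are uniformly bounded and tend weakly to $1$. Therefore $\limsup_iP^n_{1+sg_i}(\|T-1-sg_i\|_q\le a)\le1/2$. \epr

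On the convex hull of $\cP_+\cup\cP_-$, guessing the total weight of $\cP_+$ on a fine grid gives an error close to $a_0$ with a fixed positive probability. The $L_q$ quantiles of this class therefore stay apart, although its modulus tends to zero.

\section{Sharp minimax adaptivity over convex scales}\label{s6}

Call a {\it scale} any family of convex classes that is totally ordered by inclusion, each class being contained in some $\cP_0(L)$. A scale may be uncountable, and $L$ may depend on the class.

\begin{theorem}\label{adapt}
Let $\mathfrak F$ be a countable union of scales and let $\mathfrak G$ be a scale. There is a sequence of estimators $\tilde\theta_n$ with the following property. If $\cP\in\mathfrak F$ has $R_n(\cP)>0$ and is contained in a class $\cQ\in\mathfrak G$ such that
\begin{equation}\label{condA}
\omega_\cQ\big((\log n)^3/n\big)=o(R_n(\cP)),
\end{equation}
then, for every $w\in\cW$,
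\begin{equation}\label{sharp}
\lim_{n\to\infty}\ \sup_{p\in\cP}E_p^n\,w\Big(\frac{\|\tilde\theta_n-\theta(p)\|^2}{R_n(\cP)}\Big)=w(1).
\end{equation}
No sequence of estimators has a smaller lower limit, even if it depends on $\cP$ and~$w$.
\end{theorem}
\pf Condition \eqref{condA} implies \eqref{cond}, so the lower bound follows from Corollary~\ref{losses}. To construct $\tilde\theta_n$ for large $n$, we group the classes by the value of their risk.

For each of the first $n$ scales of $\mathfrak F$ and each $i\le n^4$, let $\cP^{(i)}$ be the union of those classes $\cP$ of the scale for which $R_n(\cP)<i/n^3$ and $\sup_\cP\|\theta\|\le n$. Discard empty unions. Each $\cP^{(i)}$ is convex, and
\begin{equation}\label{union}
R_n(\cP^{(i)})\le i/n^3 .
\end{equation}
To see this, consider for each $\cP$ in the union the nonrandomized estimators with $\|T\|\le n$ and maximal risk on $\cP$ at most $i/n^3$. They form a closed, bounded and convex subset of the Hilbert space $L_2(\mu^n;\HH)$. This subset is nonempty, since projecting onto the ball of radius $n$ and averaging over the randomization do not increase the risk. These subsets are nested and weakly compact, so they have a common element. This proves \eqref{union}.

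Put $z_n=(\log n)^3/n$. For $k\le n^4$, let $\cQ_k$ be the union of the classes $\cQ\in\mathfrak G$ with $\omega_\cQ(z_n)<k/n^3$, again discarding empty unions. The $\cQ_k$ are convex and nested. Any two elements of $\cQ_k$ lie in a common class of the union, so $\omega_{\cQ_k}(z_n)\le k/n^3$. In particular, $\theta$ is bounded on $\cQ_k$ by \eqref{scal}.

Apply Lemma~\ref{classes} to these $M\le n^5$ and $K\le n^4$ classes, with
$$
L=n,\qquad\eps=(\log n)^{-1/4},\qquad t=(\log n)^{3/2}.
$$
To the class $\cP^{(i)}$ assign the threshold $(1+\eps)i/n^3$, which is admissible by \eqref{markov} and \eqref{union}. The argument of the modulus in that lemma is at most $cz_n$. Let $\tilde\theta_n$ be the projection of the resulting estimator onto the ball of radius $n$.

Fix $\cP$ and $\cQ$ as in the theorem. The map $\theta$ is not constant on $\cP$. If $\theta(p)\ne\theta(q)$, the samples from $p$ and from $p+(q-p)/(2n)$ are within $1/2$ in total variation, so $\liminf n^2R_n(\cP)>0$. For large $n$ we have $\cP\subset\cP^{(i)}\cap\cQ_k\cap\cP_0(n)$ with
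$$
i/n^3\le R_n(\cP)+n^{-3},\qquad k/n^3\le\omega_\cQ(z_n)+n^{-3}.
$$
By Lemma~\ref{classes}, \eqref{scal} and \eqref{condA}, there is a sequence $\eta_n\to0$ such that
\begin{equation}\label{hp}
\sup_{p\in\cP}P_p^n\big(\|\tilde\theta_n-\theta(p)\|^2>(1+\eta_n)R_n(\cP)\big)\le\exp\{-(\log n)^{3/2}\}.
\end{equation}
On the exceptional event the argument of $w$ in \eqref{sharp} is $O(n^4)$. This event therefore contributes $o(1)$ to the risk, and \eqref{sharp} follows. \epr

In the $L_2$ case we take $\mathfrak G=\{\cP_0(L):L\ge1\}$. By \eqref{modL2}, condition \eqref{condA} then holds whenever
\begin{equation}\label{condL2}
nR_n(\cP)/(\log n)^3\to\infty .
\end{equation}
The usual smoothness classes have the form
$$
\cP(\beta,A,L)=\{p\in\cP_0(L):\ |p|_\beta\le A\},\qquad A>0,\quad L>1,
$$
where the $|\cdot|_\beta$ are seminorms, possibly infinite, that vanish on constants and are nondecreasing in $\beta>0$.

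\begin{cor}\label{semi}
In the $L_2$ case, let countably many such families of seminorms be given. There is one sequence of estimators that satisfies \eqref{sharp} for all $w\in\cW$, all these families and all $\beta,A,L$ for which $\cP(\beta,A,L)$ satisfies \eqref{condL2}.
\end{cor}
\pf Apply Theorem~\ref{adapt} to the scales $\{\cP(\beta,A',L'):\beta>0\}$ with rational $A',L'$. Given $\cP=\cP(\beta,A,L)$, take rational $A'\ge A$ and $L'\ge L$, and put $\cP'=\cP(\beta,A',L')\supset\cP$. With $\lambda=\min\{A/A',(L-1)/(L'-1)\}$ we have $\lambda\cP'+(1-\lambda)\subset\cP$. Replacing each observation by a draw from $\mu$ with probability $1-\lambda$, and rescaling the estimator, shows that $R_n(\cP')\le\lambda^{-2}R_n(\cP)$. Use \eqref{hp} for $\cP'$, and let $\lambda$ tend to $1$. \epr

For example, the corollary covers simultaneously the Besov balls $B^\beta_{u,v}$ on $[0,1]^d$, defined through periodic wavelet coefficients, for all $\beta>0$, all radii and all rational or infinite $u,v\ge1$. Their minimax risks are at least of order $n^{-2\beta/(2\beta+d)}$, so \eqref{condL2} holds. Any countable collection of other convex classes satisfying \eqref{condL2} can be added to $\mathfrak F$.

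Theorem~\ref{adapt} also applies to inverse problems, with $\mathfrak G=\mathfrak F$ a single scale. Consider deconvolution on the circle, where the Fourier coefficients of the noise are of order $|k|^{-\gamma}$ and $\theta(p)$ ranges over the densities in a $B^\beta_{\infty,\infty}$ ball. The modulus is $O(z^{\beta/(\beta+\gamma)})$, whereas the minimax risk has the classical order $n^{-2\beta/(2\beta+2\gamma+1)}$. So \eqref{condA} holds, and both the strong converse and sharp adaptation to $\beta$ follow.

\begin{thebibliography}{99}
\small
\bibitem{} Bellec, P.C. (2017). Optimal exponential bounds for aggregation of density estimators. {\it Bernoulli} {\bf 23}, 219--248.
\bibitem{} Birg\'e, L. (1983). Approximation dans les espaces m\'etriques et th\'eorie de l'estimation. {\it Z. Wahrsch. Verw. Gebiete} {\bf 65}, 181--237.
\bibitem{} Birg\'e, L. (1984). Sur un th\'eor\`eme de minimax et son application aux tests. {\it Probab. Math. Statist.} {\bf 3}, 259--282.
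\bibitem{} Cavalier, L. and Tsybakov, A.B. (2002). Sharp adaptation for inverse problems with random noise. {\it Probab. Theory Related Fields} {\bf 123}, 323--354.
\bibitem{} Dai, D., Rigollet, P. and Zhang, T. (2012). Deviation optimal learning using greedy $Q$-aggregation. {\it Ann. Statist.} {\bf 40}, 1878--1905.
\bibitem{} Donoho, D.L. and Liu, R.C. (1991). Geometrizing rates of convergence, II. {\it Ann. Statist.} {\bf 19}, 633--667.
\bibitem{} Efromovich, S. (1985). Nonparametric estimation of a density of unknown smoothness. {\it Theory Probab. Appl.} {\bf 30}, 557--568.
\bibitem{} Efromovich, S. and Pinsker, M.S. (1984). A learning algorithm for nonparametric filtering. {\it Automat. Remote Control} {\bf 45}, 1434--1440.
\bibitem{} Golubev, G.K. (1992). Nonparametric estimation of smooth probability densities in $L_2$. {\it Problems Inform. Transmission} {\bf 28}, 44--54.
\bibitem{} Juditsky, A. and Nemirovski, A. (2021). Aggregating estimates by convex optimization. arXiv:2107.07836.
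\bibitem{} Le Cam, L. (1986). {\it Asymptotic Methods in Statistical Decision Theory.} Springer, New York.
\bibitem{} Lepski, O.V. (1990). On a problem of adaptive estimation in Gaussian white noise. {\it Theory Probab. Appl.} {\bf 35}, 454--466.
\bibitem{} Liu, J., van Handel, R. and Verd\'u, S. (2018). Second-order converses via reverse hypercontractivity. arXiv:1812.10129.
\bibitem{} Ma, T., Verchand, K.A. and Samworth, R.J. (2024). High-probability minimax lower bounds. arXiv:2406.13447.
\bibitem{} Mossel, E., Oleszkiewicz, K. and Sen, A. (2013). On reverse hypercontractivity. {\it Geom. Funct. Anal.} {\bf 23}, 1062--1097.
\bibitem{} Nemirovski, A. (2000). Topics in non-parametric statistics. {\it Lecture Notes in Math.} {\bf 1738}, 85--277. Springer, Berlin.
\bibitem{} Pinsker, M.S. (1980). Optimal filtering of square integrable signals in Gaussian white noise. {\it Problems Inform. Transmission} {\bf 16}, 120--133.
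\bibitem{} Rigollet, P. (2012). Kullback--Leibler aggregation and misspecified generalized linear models. {\it Ann. Statist.} {\bf 40}, 639--665.
\bibitem{} Rigollet, P. and Tsybakov, A.B. (2007). Linear and convex aggregation of density estimators. {\it Math. Methods Statist.} {\bf 16}, 260--280. arXiv:math/0605292.
\bibitem{} Shrotriya, S. and Neykov, M. (2022). Revisiting Le Cam's equation: exact minimax rates over convex density classes. arXiv:2210.11436.
\bibitem{} Tsybakov, A.B. (1997). Asymptotically efficient signal estimation in $L_2$ under general loss functions. {\it Problems Inform. Transmission} {\bf 33}, 78--88.
\bibitem{} Tsybakov, A.B. (2009). {\it Introduction to Nonparametric Estimation.} Springer, New York.
\bibitem{} Venkataramanan, R. and Johnson, O. (2018). A strong converse bound for multiple hypothesis testing, with applications to high-dimensional estimation. {\it Electron. J. Stat.} {\bf 12}, 1126--1149.
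\bibitem{} Yang, Y. and Barron, A. (1999). Information-theoretic determination of minimax rates of convergence. {\it Ann. Statist.} {\bf 27}, 1564--1599.
\bibitem{} Zhang, C.-H. (2005). General empirical Bayes wavelet methods and exactly adaptive minimax estimation. {\it Ann. Statist.} {\bf 33}, 54--100.
\end{thebibliography}

\end{document}
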